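\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\I}{\mathcal{I}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Av}{Av}

\begin{document}
\title{Brownian Motion in a Gaussian Potential with Infinitely Many Scales: the Anomalous Exponent to All Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
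We consider Brownian motion in an isotropic Gaussian potential that fluctuates on arbitrarily many length scales, with no separation between them. We prove that the logarithm of the effective diffusivity has an asymptotic expansion to all orders in the variance per scale, with relative errors independent of the number of scales. The third coefficient is an explicit integral, which we show to be positive for the standard covariance models in every dimension $d\ge3$. It follows that the dynamical exponent in a weak log-correlated potential is $2+\gamma^2/d+c_3\gamma^6+O(\gamma^8)$ with $c_3>0$. The predicted value $2+\gamma^2/d$ is therefore false for $d\ge3$, and so is the Landau--Lifshitz--Matheron formula. We also prove bounds at arbitrary disorder, which show that the predicted effective diffusivity is correct to leading order as $d\to\infty$.
\end{abstract}

\section{Introduction}

A molecule moving through a rugged energy landscape meets barriers of many sizes, and each size slows it down a little more. The simplest model of this effect is the overdamped Langevin equation
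\begin{equation}\label{eq:sde}
dX_t=-\nabla V(X_t)\,dt+\sqrt2\,dW_t,\qquad X_t\in\R^d,
\end{equation}
with the potential measured in units of $k_BT$. If $V$ is periodic or stationary, the particle behaves at large scales like a Brownian motion with an effective diffusivity $\M\le1$. For a Gaussian potential in one dimension, Zwanzig \cite{Zw} found that $\M=\exp(-\operatorname{Var}V)$.

Duncan and Pavliotis \cite{DP} derived the effective dynamics for a periodic potential with $N$ coupled and infinitely separated scales. They pointed to the decay of $\M$ as $N\to\infty$ as a sign of anomalous diffusion. Ben Arous and Owhadi \cite{BO} proved exponential decay in $N$ when the ratios of the scales are bounded but large. Their estimates determine the rate only up to an error caused by the overlap of neighbouring scales. For infinitely many scales in uniformly elliptic media, see \cite{SXZ}. The quantity that one would most like to know is the rate itself when the scales are not separated, since it fixes the exponent of the anomalous diffusion.

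For isotropic Gaussian potentials there is a classical candidate,
\begin{equation}\label{eq:LLM}
\M=\exp\Big(-\frac{\operatorname{Var}V}{d}\Big).
\end{equation}
Written for the conductivity $e^{-V}$, this is the Landau--Lifshitz--Matheron formula \cite{LL,Ma}. It is exact for $d=1$, and for $d=2$ by duality \cite{Ke}. It is also the result of homogenizing many weak and well separated scales one at a time \cite{Ko,DDH}. A log-correlated potential has variance $\gamma^2$ per unit of logarithmic scale. For such a potential \eqref{eq:LLM} says that the time needed to travel a distance $r$ is $r^z$, with
\begin{equation}\label{eq:BCGL}
z=2+\gamma^2/d .
\end{equation}
Bouchaud, Comtet, Georges and Le Doussal \cite{BCGL} obtained this exponent from a renormalization group calculation and suggested that it has no higher order corrections; see also \cite{BG,CL}. Formal perturbation theory later indicated otherwise. Derkachov, Honkonen and Pis'mak \cite{DHP} found a three-loop correction to \eqref{eq:BCGL}, and Abramovich and Indelman \cite{AI} and De Wit \cite{DW} found a third order correction to \eqref{eq:LLM}. These calculations do not control the remainder. In the log-correlated case this is the main difficulty, because the total variance is infinite and $e^{-V}$ is not a small perturbation of a constant.

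Rigorous results are more recent. Biskup, Ding and Goswami \cite{BDG} found the exit time exponent for a planar lattice model. Armstrong, Bou-Rabee and Kuusi \cite{ABK} constructed the scaling limit of \eqref{eq:sde} in a weak log-correlated potential for all $d\ge2$. They proved \eqref{eq:BCGL} for $d=2$, and to leading order in the disorder for $d\ge3$. To our knowledge, no proof has decided whether \eqref{eq:BCGL} holds for $d\ge3$.

Here we decide this question and determine the exponent to all orders in $\gamma$. Our main result is an expansion of $\log\M$ in which the small parameter is the variance \emph{per scale}, while the total variance may be arbitrarily large. We reduce the third coefficient to a single integral and prove that it is positive in every dimension $d\ge3$. Thus the particle is strictly slower than \eqref{eq:LLM} and \eqref{eq:BCGL} predict. We complement this with two-sided bounds that need no smallness assumption.

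The proof of the expansion avoids a renormalization group induction. It rests on two estimates. First, all derivatives of $\log\M$ with respect to the spectral measure of $V$ are bounded, however large $V$ is. Second, $\log\M$ is nearly additive across a gap in the spectrum, however many scales lie beyond the gap. The potential has no such gap. But a term of order $K$ in a finite difference expansion involves only $K$ scales, so among $m$ consecutive scales it leaves a gap of length about $m/K$. This allows us to remove the smallest scale with an error smaller than any power of $\gamma$.

Several ingredients come from earlier work. Treating the smallest scale against a slowly varying background goes back to \cite{BO}. Gaussian calculus in the scale parameter is used for divergence-free drifts in \cite{CMOW}, and finite difference expansions of homogenized coefficients are used in \cite{DG}. The form of the cell problem in Section \ref{sec:formal} is that of \cite{EM}, and shifting the dimension is a standard device for Feynman integrals.

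The expansion is asymptotic, and we do not claim that it converges. Our only statement about trajectories, Corollary \ref{cor:z}, uses the convergence theorem of \cite{ABK}. The other results concern the effective diffusivity and do not depend on that paper.

Section \ref{sec:setup} contains the assumptions and the main results. In Section \ref{sec:prop} we establish general properties of $\M$, and in Section \ref{sec:coeff} we compute the first three coefficients. The expansion is proved in Section \ref{sec:proof} and the bounds at arbitrary disorder in Section \ref{sec:strong}.

\section{Setup and Statement of Main Results}\label{sec:setup}

Let $d\ge2$, and let $V$ be a centred stationary Gaussian field with spectral measure $\nu$, so that $\E[V(x)V(y)]=\int e^{ik\cdot(x-y)}\nu(dk)$. We write $|\nu|=\operatorname{Var}V(0)$ for the total mass.

\begin{assumption}\label{ass}
The measure $\nu$ is finite and rotation invariant, and $\nu(\{0\})=0$.
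\end{assumption}

No mixing rate is required. The variance per scale is
\[
\gamma(\nu)^2=\sup_{r>0}\nu\big(\{r<|k|\le er\}\big).
\]
We define the effective diffusivity by the usual variational formula,
\begin{equation}\label{eq:M}
\M(\nu)=\inf_u\frac{\E\big[e^{-V}|e_1+\nabla u|^2\big]}{\E[e^{-V}]},\qquad \Lambda(\nu)=-\log\M(\nu).
\end{equation}
The infimum is over \emph{test fields}, meaning fields $u$ that are jointly stationary with $V$ and such that $u$ and $\nabla u$ have moments of all orders. For smooth $V$, the diffusive limit of \eqref{eq:sde} is $\sqrt{2\M}\,W_t$; see \cite[Ch.~9]{KLO} for the general theory.

Formal perturbation theory gives $\Lambda(s\nu)\sim\sum_{j\ge1}s^j\Lambda_j(\nu)$. The coefficients are explicit finite sums of integrals, defined in \eqref{eq:defL} below. Our main result is that this series is valid uniformly in the number of scales.

\begin{theorem}[Uniform expansion]\label{thm:main}
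For every $K\ge1$ there is $C=C(d,K)$ such that, for every $\nu$ satisfying Assumption \ref{ass} and with $\gamma=\gamma(\nu)$,
\[
\Big|\Lambda(\nu)-\sum_{j=1}^K\Lambda_j(\nu)\Big|\le C\gamma^{2K}|\nu|,\qquad |\Lambda_K(\nu)|\le C\gamma^{2K-2}|\nu| .
\]
\end{theorem}

For $a,b,c\in\R^d$, let $\Delta(a,b,c)^2$ be their Gram determinant, and set
\begin{equation}\label{eq:K}
\K(a,b,c)=\frac{\Delta(a,b,c)^2}{|a|^2|b|^2|c|^2}\cdot\frac{(a\cdot b)(b\cdot c)(c\cdot a)}{|a+b|^2\,|b+c|^2\,|a+b+c|^2}.
\end{equation}

\begin{proposition}[The first three coefficients]\label{prop:three}
Under Assumption \ref{ass},
\[
\Lambda_1(\nu)=\frac{|\nu|}{d},\qquad\Lambda_2(\nu)=0,\qquad\Lambda_3(\nu)=\frac1d\int\K\,d\nu^{\otimes3}.
\]
\end{proposition}

Hence $\log\M=-d^{-1}\operatorname{Var}V\,(1+O(\gamma^4))$, however large $\operatorname{Var}V$ is. The kernel $\K$ vanishes when $d=2$. For $d\ge3$ it takes both signs, but its average has a sign.

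\begin{proposition}[Failure of the Landau--Lifshitz--Matheron formula]\label{prop:sign}
Let $d\ge3$. Suppose that the covariance of $V$ is $\int e^{-\alpha|x|^2}\pi(d\alpha)$, where $\pi$ is a nonzero finite positive measure on $(0,\infty)$. Then $\Lambda_3(\nu)>0$. In particular, $\M(s\nu)<e^{-s|\nu|/d}$ for all sufficiently small $s>0$.
\end{proposition}

This class contains the Gaussian, exponential and Mat\'ern covariances.

We turn to log-correlated potentials. Let $\ell_n$ be the measure with density $|S^{d-1}|^{-1}|k|^{-d}$ on $\{e^{-n}<|k|\le1\}$. It has mass $n$, and $\gamma^2\ell_n$ describes a potential with variance $\gamma^2$ per scale on all scales between $1$ and $e^n$.

\begin{theorem}[The exponent to all orders]\label{thm:log}
There are numbers $c_1,c_2,\dots$, depending only on $d$, with the following property. Let $\gamma\le1$ and $n\ge1$. Let $\nu$ satisfy Assumption \ref{ass} and $\|\nu-\gamma^2\ell_n\|_{TV}\le C_0\gamma^2$. Then, for every $K$,
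\[
\Big|\log\M(\nu)+n\sum_{j=1}^Kc_j\gamma^{2j}\Big|\le C(d,K,C_0)\,\big(\gamma^2+n\gamma^{2K+2}\big).
\]
We have $c_1=1/d$, $c_2=0$ and
\begin{equation}\label{eq:c3}
c_3=\frac1d\int_0^\infty\!\!\int_0^\infty\E\,\K(r\omega_1,\omega_2,r'\omega_3)\,\frac{dr}{r}\frac{dr'}{r'},
\end{equation}
where the $\omega_i$ are independent uniform unit vectors. If $d\ge3$, then $c_3>0$.
\end{theorem}

To pass to trajectories, fix a smooth isotropic covariance function $\mathcal C$, supported in $\{|x|\le1/3\}$, with $\mathcal C(0)=1$. Let $V_0,V_1,\dots$ be independent centred Gaussian fields, where $V_l$ has covariance $\gamma^2\int_{l\log3}^{(l+1)\log3}\mathcal C(e^{-t}x)\,dt$. Let $X$ solve \eqref{eq:sde} with $X_0=0$ and
\[
V(x)=\sum_{l\ge0}\big(V_l(x)-V_l(0)\big),
\]
and let $\M_N$ be the effective diffusivity of $V_0+\dots+V_N$. For small $\gamma$ this potential satisfies the hypotheses of \cite[Theorem A]{ABK}. That theorem states that, as the integer $N$ tends to infinity, the annealed law of $Z^N_t=3^{-N}X_{9^Nt/\M_N}$ converges to the law of a continuous process $Z$ that is not constant.

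\begin{corollary}[The dynamical exponent]\label{cor:z}
For small $\gamma>0$ there is a unique number $z_d(\gamma)$ such that $(Z_{3^{z_d}t})_{t\ge0}$ and $(3Z_t)_{t\ge0}$ have the same annealed law. It does not depend on $\mathcal C$, and it has the asymptotic expansion $z_d(\gamma)\sim2+\sum_jc_j\gamma^{2j}$. In particular, for $d\ge3$ and small $\gamma$,
\[
z_d(\gamma)=2+\frac{\gamma^2}{d}+c_3\gamma^6+O(\gamma^8)>2+\frac{\gamma^2}{d}.
\]
\end{corollary}

Our last result holds at every temperature.

\begin{theorem}[Arbitrary disorder]\label{thm:strong}
There is an absolute constant $C$ such that, for all $d\ge2$ and all $\nu$ satisfying Assumption \ref{ass}, with $\gamma=\gamma(\nu)$,
\[
\frac{|\nu|}{d+C\gamma^2\sqrt d}\le-\log\M(\nu)\le\frac{|\nu|}{d}\Big(1+C\,\frac{\gamma+\gamma^4}{\sqrt d}\Big)^2 .
\]
\end{theorem}

\begin{remark}
For every $\gamma>0$, it follows that $\M(\gamma^2\ell_n)$ decays like a power of the length $e^n$. The upper and lower exponents are both $(\gamma^2/d)(1+O_\gamma(d^{-1/2}))$.
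\end{remark}

\section{Properties of the Effective Diffusivity}\label{sec:prop}

Put $h=-V$ and $\kappa=e^h$, and define
\[
\A(\nu)=\inf_u\E\big[\kappa|e_1+\nabla u|^2\big],\qquad\text{so that}\qquad\Lambda(\nu)=\tfrac12|\nu|-\log\A(\nu).
\]
These definitions make sense for any finite even measure, and they are invariant under dilations of $\nu$. Conditioning $u$ on $h$ does not increase the energy. The infimum therefore does not depend on the probability space.

\subsection{Variational bounds}

Let $G$ be the minimizer in the $L^2(\kappa)$ closure of the fields $e_1+\nabla u$, and let $J=\kappa G$. A \emph{current} is a stationary vector field $J'\in L^2(\kappa^{-1})$ such that $\E[J'\cdot\nabla u]=0$ for every test field $u$. Thus $J$ is a current and $\E[J\cdot e_1]=\A$.

For any current $J'$ and any $G'=e_1+\nabla u$, we have $\E[J'\cdot G]=\E[J'\cdot e_1]$ and $\E[\kappa G'\cdot G]=\A$. By the Cauchy--Schwarz inequality,
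\begin{align}
\A&\ge2\E[J'\cdot e_1]-\E\big[\kappa^{-1}|J'|^2\big],\label{eq:dual}\\
\big|\A-\E[J'\cdot e_1]\big|^2&\le\A\,\E\big[\kappa^{-1}|\kappa G'-J'|^2\big].\label{eq:resid}
\end{align}

\begin{lemma}\label{lem:lip}
We have $0\le\Lambda(\nu+\mu)-\Lambda(\nu)\le|\mu|$. Consequently $|\Lambda(\nu)-\Lambda(\nu')|\le\|\nu-\nu'\|_{TV}$.
\end{lemma}

\begin{proof}
Add to $h$ an independent field with spectral measure $\mu$. Keeping the same test fields gives $\A(\nu+\mu)\le e^{|\mu|/2}\A(\nu)$. Using the current $e^{-|\mu|/2}J$ in \eqref{eq:dual} gives $\A(\nu+\mu)\ge e^{-|\mu|/2}\A(\nu)$. For the last claim, compare both measures with $\nu\wedge\nu'$.
\end{proof}

\subsection{Periodic approximation}

Call a measure \emph{periodic} if it is supported on finitely many nonzero points of $(2\pi/L)\mathbb Z^d$ and is invariant under signed permutations of the coordinates. Then $h$ is a random trigonometric polynomial on the torus of side $L$, and $G$ solves the periodic cell problem $\nabla\cdot(\kappa G)=0$.

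Suppose that $\nu$ satisfies Assumption \ref{ass} and has compact support in $\R^d\setminus\{0\}$. Let $\nu^L$ be its image under rounding to the nearest point of $(2\pi/L)\mathbb Z^d$. This measure is periodic for large $L$.

\begin{lemma}\label{lem:per}
As $L\to\infty$, $\A(\nu^L)\to\A(\nu)$.
\end{lemma}

\begin{proof}
Call a field \emph{local} if it is a spatial mollification of $\Phi(h(\cdot+x_1),\dots,h(\cdot+x_m))$, with $\Phi$ bounded and continuous. Local test fields suffice in the definition of $\A(\nu)$. The Gaussian fields converge in law locally uniformly, and the weights $\kappa^{\pm1}$ are uniformly integrable. Hence $\limsup\A(\nu^L)\le\A(\nu)$.

Next apply \eqref{eq:dual} with $J'$ equal to a constant plus the divergence of a local skew matrix field. Optimizing over $J'$ and using the projection theorem, we get
\[
\liminf\A(\nu^L)\ge\min_g\E\big[\kappa|e_1+g|^2\big],
\]
where $g\in L^2(\kappa)$ ranges over curl-free fields of mean zero. It suffices to prove that $\E[g\cdot J]=0$, since then $\E[\kappa|e_1+g|^2]\ge2\E[J\cdot(e_1+g)]-\A=\A$.

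The field $h$ is smooth, and it is ergodic because $\nu$ has no atoms. By H\"older's inequality, $g$ and $J$ belong to $L^p$ for every $p<2$. Write $g(R\,\cdot)=\nabla w_R$, where $w_R$ has mean zero on the unit ball. Take $p$ close to $2$. By the ergodic theorem and Rellich's theorem, $w_R\to0$ almost surely in $L^{p/(p-1)}$ of that ball. For a smooth cutoff $\eta$ supported in the ball, it follows that
\[
\int\eta\,(g\cdot J)(R\,\cdot)=-\int w_R\,J(R\,\cdot)\cdot\nabla\eta\longrightarrow0 .
\]
The left side converges to $\E[g\cdot J]\int\eta$.
\end{proof}

\subsection{Dependence on the potential}

Let $\nu$ be periodic. We write $(\cdot,\cdot)$ for the inner product of $L^2$ on the torus with normalized volume, and $\|Y\|^2=\E(Y,Y)$. Let $\Pi$ be the orthogonal projection onto $\mathcal G=\{\kappa^{1/2}\nabla u\}$, where $u$ ranges over periodic $H^1$ functions, and put
\[
F=\kappa^{1/2}G,\qquad\cS=1-2\Pi,\qquad\psi_k(x)=e^{ik\cdot x}.
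\]
Then $\A=\|F\|^2$, and $\cS$ is an isometry for every $h$.

Let $\partial_\psi$ denote the derivative with respect to $h$ in the direction $\psi$, extended complex linearly. Replacing $h$ by $h+s\psi$ multiplies both $\mathcal G$ and $F+\mathcal G$ by $e^{s\psi/2}$. Differentiating the relation $F\perp\mathcal G$ gives $\partial_\psi F=\frac12\psi F-\Pi\psi F$. Differentiating the projection gives $\partial_\psi\Pi=\frac12[(1-\Pi)\psi\Pi+\Pi\psi(1-\Pi)]$. Equivalently,
\begin{equation}\label{eq:rules}
\partial_\psi F=\tfrac12\cS\psi F,\qquad\partial_\psi\cS=\tfrac12(\cS\psi\cS-\psi).
\end{equation}
We write $\delta_\mu f(\nu)=f(\nu+\mu)-f(\nu)$, and $\partial_\mu$ for the corresponding one-sided derivative.

\begin{lemma}\label{lem:diff}
For periodic measures with a common period,
\begin{gather}
\partial_\mu\Lambda(\nu)=\frac1{\A(\nu)}\int\|\Pi\psi_kF\|^2\,\mu(dk),\label{eq:first}\\
|\delta_{\mu_1}\cdots\delta_{\mu_j}\Lambda(\nu)|\le C_j|\mu_1|\cdots|\mu_j|,\label{eq:diff}
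\end{gather}
where $C_j$ depends only on $j$. The bound \eqref{eq:diff} also holds under Assumption \ref{ass}.
\end{lemma}

\begin{proof}
For a function $\Phi$ of $h$, the heat equation for finite dimensional Gaussian measures reads
\[
\partial_\mu\E\Phi=\frac12\int\E[\partial_{\psi_k}\partial_{\psi_{-k}}\Phi]\,\mu(dk).
\]
By \eqref{eq:rules}, $\partial_\psi^2(F,F)=(\psi F,\cS\psi F)$ for real $\psi$. This gives \eqref{eq:first}.

A derivative of $(F,F)$ of any fixed order, in directions $\psi_k$, is a finite combination of terms $(F,WF)$, where $W$ is a product of the isometries $\cS$ and $\psi_k$. Hence $|\partial_{\mu_1}\cdots\partial_{\mu_j}\A|\le C_j\A\prod_i|\mu_i|$. The chain rule and integration give \eqref{eq:diff}. The last claim follows from Lemmas \ref{lem:lip} and \ref{lem:per}.
\end{proof}

The corrected field $F$ depends strongly on $h$. The next lemma shows that derivatives of $h$ can nevertheless be estimated in the presence of $F$.

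\begin{lemma}\label{lem:ibp}
Let $\nu$ be periodic. Let $\phi$ be the real field obtained by applying a Fourier multiplier $m$ to $h$. Let $Y$ be an $L^2$ vector field depending smoothly on $h$, such that $Y$ and its derivative in $h$ grow at most exponentially. Then
\begin{equation}\label{eq:ibp}
\|\phi Y\|\le\Big(\int|m|^2d\nu\Big)^{1/2}\|Y\|+2\int|m(q)|\,\|\partial_{\psi_q}Y\|\,\nu(dq).
\end{equation}
Moreover, with $m_p=\int|q|^p\nu(dq)$,
\begin{equation}\label{eq:grad}
\|\kappa^{1/2}\nabla G\|^2\le\frac{m_2}{\sqrt d}\,\A,\qquad\|\kappa^{-1/2}\nabla J\|^2\le C(d)\,(m_2+m_1^2)\,\A .
\end{equation}
\end{lemma}

\begin{proof}
Gaussian integration by parts gives
\[
\E[\phi(x)\Phi]=\int m(q)e^{iq\cdot x}\,\E[\partial_{\psi_{-q}}\Phi]\,\nu(dq).
\]
Take $\Phi=\phi(x)|Y(x)|^2$ and average in $x$. We obtain
\[
\|\phi Y\|^2\le\|Y\|^2\int|m|^2d\nu+2\|\phi Y\|\int|m(q)|\,\|\partial_{\psi_q}Y\|\,\nu(dq),
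\]
which implies \eqref{eq:ibp}.

Differentiate the equation $\nabla\cdot G+\nabla h\cdot G=0$ and test it against $\kappa G$. Since $\nabla G$ is symmetric, this gives $\|\kappa^{1/2}\nabla G\|^2=\E(F,\nabla^2h\,F)$. Now integrate $\nabla^2h$ by parts as above, using $\|\partial_{\psi_q}F\|=\frac12\|F\|$. The result is at most $\|F\|\int|q|\,\|q\cdot F\|\,\nu(dq)$. By cubic symmetry, $\int\|q\cdot F\|^2\nu(dq)=m_2\|F\|^2/d$, so the first bound in \eqref{eq:grad} follows from the Cauchy--Schwarz inequality. For the second, write $\kappa^{-1/2}\partial_iJ=(\partial_ih)F+\kappa^{1/2}\partial_iG$ and apply \eqref{eq:ibp} with $Y=F$.
\end{proof}

\section{Properties of the Expansion Coefficients}\label{sec:coeff}

\subsection{The formal series}\label{sec:formal}

Let $S$ be the Fourier multiplier on stationary fields with symbol
\[
S(k)=I-2\,\frac{k\otimes k}{|k|^2}\quad(k\ne0),\qquad S(0)=0 .
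\]
It acts on matrix fields column by column. Put $T=\tanh(h/2)$ and consider the formal series
\[
Q=T+TST+TSTST+\cdots,\qquad\text{which solves}\qquad Q=T(I+SQ).
\]
Let $Q_j$ be its part of degree $j$ in $h$. Then $\E Q_j=0$ for odd $j$, and by symmetry $\E Q_{2j}=\tau_j(\nu)I$ for a scalar $\tau_j(\nu)$. We define the $\Lambda_j$ by the identity of formal power series
\begin{equation}\label{eq:defL}
\sum_{j\ge1}s^j\Lambda_j(\nu)=\frac{s|\nu|}2-2\artanh\Big(\sum_{j\ge1}s^j\tau_j(\nu)\Big).
\end{equation}

By Wick's rule, $\tau_j$ is a finite combination of integrals against $\nu^{\otimes j}$ of products of matrices $S(\cdot)$, evaluated at sums of the $j$ momenta. Thus $\Lambda_j$ is homogeneous of degree $j$, invariant under dilations and continuous in total variation, and $|\Lambda_j(\nu)|\le C|\nu|^j$. Since $\nu$ has no atoms, each of these sums is either identically zero or almost everywhere nonzero. Therefore $\tau_j(\nu^L)\to\tau_j(\nu)$.

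\subsection{Proof of Proposition \ref{prop:three}}

Write the last term in \eqref{eq:defL} as $\frac2d\tr\artanh\E Q$. Only even powers of $T$ contribute to $\E Q$, and $\artanh$ is odd. So each nonzero term is an integral of the trace of a product of an \emph{odd} number of reflections. Up to third order, the momenta lie in the span of three vectors $a,b,c$.

Identify vectors in a three dimensional space containing $a,b,c$ with combinations of the Pauli matrices, and write $[v_1\cdots v_r]=\frac1{2i}\tr(v_1\cdots v_r)$. The bracket is cyclic, and $[v_1v_2v_3]=\det(v_1,v_2,v_3)$. For a unit vector $v$, the reflection $S(v)$ is the map $u\mapsto-vuv$. Conjugation by a unitary $2\times2$ matrix $U$ is a rotation with trace $|\tr U|^2-1$. Hence, for odd $r$,
\begin{equation}\label{eq:trace}
\tr\big(S(v_1)\cdots S(v_r)\big)=(d-2)-4w^2,\qquad w^2=\frac{[v_1\cdots v_r]^2}{|v_1|^2\cdots|v_r|^2}.
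\end{equation}
If the $v_i$ are coplanar, then $w=0$. This covers the case $d=2$.

The terms $d-2$ add up to $d-2$ times the value obtained by replacing $S$ with the scalar operator $Q\mapsto Q-\E Q$. In that case the equation $Q=T(1+Q-\E Q)$ gives
\[
\frac{1+\E Q}{1-\E Q}=\E\,\frac{1+T}{1-T}=e^{|\nu|/2}.
\]
These terms therefore contribute $(d-2)|\nu|/(2d)$ to $2\artanh\E Q$, and nothing of higher order. Since $w=0$ at the first two orders, $\Lambda_1=|\nu|/d$ and $\Lambda_2=0$.

It remains to add up the terms $w^2$ at third order. Put $p=a+b+c$, $P=|p|^2$ and
\[
A=|a|^2,\quad B=|b|^2,\quad C=|c|^2,\quad x=|a+b|^2,\quad y=|b+c|^2,\quad z=|c+a|^2 .
\]
Expand $T=\frac h2-\frac13(\frac h2)^3+\cdots$. There are three kinds of contribution.

First, six linear factors have ten Wick pairings in which no intermediate momentum vanishes. We evaluate their brackets using
\[
uvu=2(u\cdot v)u-|u|^2v,\qquad a(a+b)b=Ab+Ba,\qquad(a+b)p(b+c)=Pb+cpa .
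\]
\[
\begin{array}{c|l|c|c}
&\text{momenta}&\pm[\,\cdots]/\Delta&w^2/\Delta^2\\\hline
1&a,\ a+b,\ b,\ b+c,\ c&B&B/(ACxy)\\
2&a,\ a+b,\ b,\ b+c,\ b&B&1/(Axy)\\
3&a,\ a+b,\ a,\ a+c,\ c&A&1/(Cxz)\\
4&a,\ a+b,\ a,\ a+c,\ a&A&1/(Axz)\\
5&a,\ a+b,\ p,\ b+c,\ c&x+y-B&(x+y-B)^2/(ACxyP)\\
6&a,\ a+b,\ p,\ b+c,\ b&x-B&(x-B)^2/(ABxyP)\\
7&a,\ a+b,\ p,\ a+c,\ c&z-A&(z-A)^2/(ACxzP)\\
8&a,\ a+b,\ p,\ a+c,\ a&A&1/(xzP)\\
9&a,\ a+b,\ p,\ a+b,\ b&x&1/(ABP)\\
10&a,\ a+b,\ p,\ a+b,\ a&0&0
\end{array}
\]

Second, take one cubic and three linear factors. Then $w\ne0$ only if the cubic factor is paired with all three linear ones. This gives the weight $-\frac13\cdot3!=-2$ for each of its four positions. Up to reversal, the momenta are $(p,a+b,a)$ for the two outer positions and $(a,b+c,c)$ for the two inner ones.

Third, the cubic term of $\artanh$ has weight $\frac13$ and momenta $(a,b,c)$. Terms with only two factors $T$ have $w=0$.

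Each Wick pair carries a factor $\frac14$, so
\[
\Lambda_3=\frac2d\cdot\frac4{4^3}\int\Delta^2Y\,d\nu^{\otimes3},\qquad Y=(\text{sum of the last column})-\frac4{AxP}-\frac4{ACy}+\frac1{3ABC}.
\]
Each term of $\Delta^2Y$ is bounded, so we may permute $a,b,c$ term by term. Exchange $a$ and $b$ in rows 3, 4, 7 and 8, and put
\[
\xi=\frac{A+B}x,\qquad\eta=\frac{B+C}y,\qquad\zeta=\frac{C+A}z .
\]
Then $ABC\,Y$ becomes
\[
\xi\eta+\frac{\eta x+\xi y+2B-2B(\xi+\eta)+B\xi\eta}P+\frac CP-\frac{4BC}{xP}-\frac{4B}y+\frac13 .
\]
Here $\xi\eta$ comes from rows 1--4, and the first fraction comes from rows 5--8.

Let $N=A+B+C$, so that $x+y+z=P+N$. Let $s_1,s_2,s_3$ be the elementary symmetric functions of $\xi,\eta,\zeta$, and let $s_*=B\xi\eta+C\eta\zeta+A\zeta\xi$. Three times the average of the last display over the permutations of $a,b,c$ is
\[
1-s_1+s_2+\frac{N(1-s_1)+s_*}P=(1-\xi)(1-\eta)(1-\zeta)\,\frac{P+N}P,
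\]
where we used $(P+N)s_3=Ns_2-s_*$. Since $1-\xi=2a\cdot b/x$, and similarly for $\eta$ and $\zeta$, this equals
\[
\frac{8(a\cdot b)(b\cdot c)(c\cdot a)}P\Big(\frac1{xy}+\frac1{yz}+\frac1{zx}\Big).
\]
Thus $\Delta^2Y$ and $8\K$ have the same symmetrization, and the proposition follows.\qed

\subsection{The sign of the third coefficient}

Proposition \ref{prop:sign} follows by integrating the next lemma over the three variances. Its last assertion then follows from Theorem \ref{thm:main}.

\begin{lemma}\label{lem:pos}
Let $d\ge3$, and let $a,b,c$ be independent, centred, isotropic and nondegenerate Gaussian vectors in $\R^d$, with arbitrary variances. Then $\E\,\K(a,b,c)>0$.
\end{lemma}

\begin{proof}
\emph{Step 1: a shift of dimension.} The Gram matrix of three uniform unit vectors in $\R^d$ has density proportional to $\det^{(d-4)/2}$. Up to a positive constant, the first factor in \eqref{eq:K} therefore turns this law into the corresponding law in dimension $D=d+2$. Moreover, a $\chi^2_d$ variable is the product of a $\chi_D^2$ variable and an independent $\mathrm{Beta}(d/2,1)$ variable. So it suffices to prove that
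\[
\E\,\frac{(a\cdot b)(b\cdot c)(c\cdot a)}{xyP}>0
\]
for independent isotropic Gaussian vectors in $\R^D$, where $D\ge5$. This expectation converges absolutely.

\emph{Step 2: Gaussian representation.} Write each of $1/x$, $1/y$ and $1/P$ as an integral of exponentials, for example $1/P=\frac12\int_0^\infty e^{-tP/2}dt$. Fix the parameters for $x$ and $y$. Under the resulting weight, the triples $(a_i,b_i,c_i)$, $1\le i\le D$, are independent Gaussian vectors with a common precision matrix $R$, and $R_{13}=0$.

The factor $e^{-tP/2}$ changes the precision matrix to $R+t\mathbf 1\mathbf 1^\top$. It contributes the weight $(1+tH)^{-D/2}$, where $H=\mathbf 1^\top R^{-1}\mathbf 1$. In the variable $\tau=tH/(1+tH)\in(0,1)$, this weight has density proportional to $(1-\tau)^{D/2-2}$. After normalization,
\begin{equation}\label{eq:beta}
\E\tau^2=\frac8{D(D+2)},\qquad\E\tau^3=\frac{48}{D(D+2)(D+4)}.
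\end{equation}

Given $\tau$, let $v_1,v_2,v_3$ be the variances of a triple and $\rho_{ij}$ its correlations. Wick's rule gives $\E[(a\cdot b)(b\cdot c)(c\cdot a)\mid\tau]=Dv_1v_2v_3\,\Theta$, where
\[
\Theta=1+(D+1)(\rho_{12}^2+\rho_{23}^2+\rho_{13}^2)+(D^2+3D+4)\rho_{12}\rho_{23}\rho_{13}.
\]

\emph{Step 3: a lower bound on $\Theta$.} Write $m=\rho_{12}\rho_{23}$ and $\rho_{13}=m-r$. Then $|r|$ is at most the absolute value of the partial correlation of the first and third variables given the second. That is,
\[
|r|\le\frac{t}{\sqrt{(R_{11}+t)(R_{33}+t)}}\le\frac t{t+\sqrt{R_{11}R_{33}}}.
\]
Restrict the supremum in $H=\sup_u(2\,\mathbf 1\cdot u-u\cdot Ru)$ to $u_2=0$. This gives $H\ge R_{11}^{-1}+R_{33}^{-1}\ge2/\sqrt{R_{11}R_{33}}$. Hence $|r|\le\tau/(2-\tau)\le1$. By convexity of $(2-\tau)^{-2}$, we get $r^2\le(\tau^2+3\tau^3)/4$.

Now $\rho_{12}^2+\rho_{23}^2+\rho_{13}^2\ge2|m|+(m-r)^2\ge r^2$, and $m(m-r)\ge-r^2/4$. Therefore
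\[
\Theta\ge1-\frac{D(D-1)}4\,r^2\ge\Theta_0(\tau):=1-\frac{D(D-1)}{16}(\tau^2+3\tau^3).
\]
Both $v_1v_2v_3$ and $\Theta_0$ are nonincreasing in $\tau$. Chebyshev's association inequality and \eqref{eq:beta} give
\[
\E[v_1v_2v_3\Theta]\ge\E[v_1v_2v_3]\,\E\Theta_0=\E[v_1v_2v_3]\,\frac{D^2-9D+38}{2(D+2)(D+4)}>0 .\qedhere
\]
\end{proof}

\section{Proof of the Uniform Expansion}\label{sec:proof}

By Lemma \ref{lem:lip} and the continuity of the $\Lambda_j$, we may assume that all spectral measures have compact support in $\R^d\setminus\{0\}$. Constants in this section depend on $d$ and $K$. The proof has three steps.
\begin{enumerate}
\item We construct approximate correctors for a potential of small variance.
\item We use them to show that $\Lambda$ is nearly additive across a spectral gap, uniformly in the number of larger scales.
\item We remove the gap by means of a finite difference expansion.
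\end{enumerate}

\subsection{Constructing the test fields}

For a vector field $\chi$, let $\nabla\chi$ be the matrix with columns $\nabla\chi_i$. For skew matrix fields $\Psi_1,\dots,\Psi_d$, let $\nabla\cdot\Psi$ be the matrix with columns $\nabla\cdot\Psi_i$. These columns are divergence free.

\begin{lemma}\label{lem:test}
Let $h'$ have periodic spectral measure $\mu$, with $|\mu|$ sufficiently small, and let $\kappa'=e^{h'}$. Put
\[
\bar\tau=\sum_{j\le K}\tau_j(\mu),\qquad\beta=\frac{1+\bar\tau}{1-\bar\tau},\qquad\omega(\theta)=\sup_{k_0}\mu(\{|k-k_0|\le\theta\}).
\]
For each $\theta>0$ there are stationary fields $\chi$ and $\Psi$, polynomial in $h'$, with the following property. The residual $\mathcal R=\kappa'(I+\nabla\chi)-\beta(I+\nabla\cdot\Psi)$ and these fields satisfy
\[
\|\chi\|_{L^4}+\|\Psi\|_{L^4}\le C/\theta,\qquad\|\mathcal R\|_{L^4}\le C\big(|\mu|^{K+1}+\omega(\theta)^{1/2}\big).
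\]
\end{lemma}

\begin{proof}
Form $T$ and the $Q_j$ of Section \ref{sec:formal} from $h'$. By induction, $Q_j$ is a sum of multiple Wiener integrals of orders $i\le j$, whose kernels in Fourier variables are bounded by $C|\mu|^{(j-i)/2}$. Indeed, $S$ multiplies a kernel by a bounded matrix, while multiplication by $h'$ either adds a variable or integrates one against $\mu$.

All $L^p$ norms with $p<\infty$ are comparable on polynomials of bounded degree in a Gaussian field \cite[Ch.~5]{Ja}. So $\|Q_j\|_{L^p}\le C_p|\mu|^{j/2}$. The sum $Q'=\sum_{j\le2K+1}Q_j$ therefore satisfies
\[
\E Q'=\bar\tau I,\qquad\|Q'-T(I+SQ')\|_{L^8}\le C|\mu|^{K+1}.
\]

The spectral measure of $Q'-\E Q'$ is bounded by $C\sum_{i=1}^{2K+1}\mu^{*i}$, and so it gives mass at most $C\omega(\theta)$ to $\{|k|\le\theta\}$. Let $\tilde Q$ be the part of $Q'$ with frequencies $|k|>\theta$. Put $U=\bar\tau I+\tilde Q$ and $U'=I+S\tilde Q$. Then
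\[
\|U-TU'\|_{L^8}\le C\big(|\mu|^{K+1}+\omega(\theta)^{1/2}\big).
\]

The columns of $(S-1)\tilde Q$ are gradients and those of $(S+1)\tilde Q$ are divergence free. All their frequencies exceed $\theta$. Hence
\[
U'-U=(1-\bar\tau)(I+\nabla\chi),\qquad U'+U=(1+\bar\tau)(I+\nabla\cdot\Psi),
\]
with $\chi$ and $\Psi$ of size at most $C/\theta$. Finally, $\kappa'=(1+T)/(1-T)$ gives $(1-\bar\tau)\mathcal R=(\kappa'+1)(TU'-U)$.
\end{proof}

\subsection{Additivity across a spectral gap}

\begin{proposition}\label{prop:gap}
Let $\mu$ and $\rho$ satisfy Assumption \ref{ass}, with $\gamma(\rho)\le1$. Suppose that $\mu$ is supported in $\{|k|\ge r\}$ and $\rho$ in $\{|k|\le\epsilon r\}$, where $r>0$ and $0<\epsilon\le1$. Then
\begin{equation}\label{eq:gap}
\Big|\Lambda(\rho+\mu)-\Lambda(\rho)-\sum_{j\le K}\Lambda_j(\mu)\Big|\le C\big(|\mu|^{K+1}+\epsilon^{1/3}\big).
\end{equation}
In particular, taking $\rho=0$ and letting $\epsilon\to0$,
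\begin{equation}\label{eq:taylor}
\Big|\Lambda(\mu)-\sum_{j\le K}\Lambda_j(\mu)\Big|\le C|\mu|^{K+1}.
\end{equation}
\end{proposition}

The constant does not depend on $|\rho|$.

\begin{proof}
By dilation we may take $r=1$. By Lemma \ref{lem:lip} we may assume that $|\mu|$ is small, since otherwise the claim is immediate.

Let $\kappa,G,J$ belong to $\rho^L$. Let $\kappa',\chi,\Psi,\beta$ be given by Lemma \ref{lem:test} for an independent field with spectral measure $\mu^L$. Summing over repeated indices, define
\[
G'=G+\nabla(\chi_iG_i),\qquad J'=\beta\big(J+\nabla\cdot(\Psi_iJ_i)\big).
\]
Then $J'$ is a current, $\E[J'\cdot e_1]=\beta\A(\rho^L)$, and
\[
\kappa\kappa'G'-J'=\mathcal RJ+\kappa\kappa'\chi_i\nabla G_i-\beta\Psi_i\nabla J_i .
\]
Each term is the product of a function of one field and a function of the other, so its weighted second moment factorizes. Summing over shells gives $\int|q|^p\rho(dq)\le C\epsilon^p$ for $p=1,2$. By \eqref{eq:grad} and Lemma \ref{lem:test}, for large $L$,
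\[
\|(\kappa\kappa')^{-1/2}(\kappa\kappa'G'-J')\|\le C\A(\rho^L)^{1/2}\big(|\mu|^{K+1}+\omega(\theta)^{1/2}+\epsilon/\theta\big).
\]

Apply \eqref{eq:resid} to the conductivity $\kappa\kappa'$. The ratio $\A(\rho^L+\mu^L)/\A(\rho^L)$ and the number $\beta$ are both bounded above and below, so
\[
\big|\log\A(\rho^L+\mu^L)-\log\A(\rho^L)-2\artanh\bar\tau\big|\le C\big(|\mu|^{K+1}+\omega(\theta)^{1/2}+\epsilon/\theta\big).
\]
Since $\mu$ is isotropic and supported in $\{|k|\ge1\}$, we have $\limsup_L\omega(\theta)\le C\theta$ for $\theta\le1$. Let $L\to\infty$, choose $\theta=\epsilon^{2/3}$, and use \eqref{eq:defL}.
\end{proof}

\subsection{Removing the scale separation}

Let $\hat\nu$ satisfy Assumption \ref{ass} with $\gamma(\hat\nu)\le1$. Split the frequencies into the shells $\{e^l<|k|\le e^{l+1}\}$. Suppose that $\hat\nu=\hat\nu_1+\dots+\hat\nu_n$, where the $\hat\nu_i$ are the restrictions of $\hat\nu$ to successive nonempty groups of consecutive shells. We order them from high to low frequency and assume that $|\hat\nu_i|\le2$. Put $\hat\nu_i=0$ for $i>n$, and $\hat\nu_\I=\sum_{i\in\I}\hat\nu_i$.

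For $0\le s\le1$, the contribution of the smallest scale is
\[
g(s)=\Lambda(s\hat\nu_{[1,n]})-\Lambda(s\hat\nu_{[2,n]}).
\]
Let $g_j=\Lambda_j(\hat\nu_{[1,n]})-\Lambda_j(\hat\nu_{[2,n]})$. Define $g^m(s)$ and $g^m_j$ in the same way, with $m$ in place of $n$.

\begin{proposition}\label{prop:incr}
There are $c,C>0$, depending only on $d$ and $K$, such that for $j\le K$, $m\ge1$ and $0\le s\le1$,
\[
|g_j|\le C,\qquad|g_j-g_j^m|\le Ce^{-cm},\qquad\Big|g(s)-\sum_{j\le K}g_js^j\Big|\le Cs^{K+1}.
\]
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:local}
|g(s)-g^m(s)|\le Cm^K\big(s^{K+1}+e^{-m/(3K)}\big).
\end{equation}
Write $\delta_\I=\prod_{i\in\I}\delta_{s\hat\nu_i}$. Let $\rho$ be either $0$ or $s\hat\nu_{(m,n]}$. Telescoping $K$ times gives
\[
\delta_{\{1\}}\Lambda(\rho+s\hat\nu_{[2,m]})=\sum_{|\I|\le K}\delta_\I\Lambda(\rho)+\sum_{|\I|=K+1}\delta_\I\Lambda(\rho+s\hat\nu_{(\max\I,m]}),
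\]
where both sums run over sets $\I\subset[1,m]$ that contain $1$. For the two choices of $\rho$, the left side is $g^m(s)$ and $g(s)$ respectively. By \eqref{eq:diff}, the second sum is at most $Cm^Ks^{K+1}$ in absolute value.

Now fix $\I$ in the first sum. Its complement in $[1,m]$ contains a run of at least $m/K-1$ consecutive indices. Let $\I'$ be the part of $\I$ before this run, so that $1\in\I'$. For every $\mathcal B\subset\I$, Proposition \ref{prop:gap} gives
\[
\Lambda(\rho+s\hat\nu_{\mathcal B})=\Lambda(\rho+s\hat\nu_{\mathcal B\setminus\I'})+\sum_{j\le K}\Lambda_j(s\hat\nu_{\mathcal B\cap\I'})+O\big(s^{K+1}+e^{-m/(3K)}\big).
\]
The quantity $\delta_\I\Lambda(\rho)$ is the alternating sum of the left side over $\mathcal B$. The first term on the right cancels in this sum, because it does not depend on whether $1\in\mathcal B$. The second term does not depend on $\rho$. So the two values of $\delta_\I\Lambda(\rho)$ agree up to the stated error. There are at most $Cm^K$ sets $\I$, and \eqref{eq:local} follows.

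By \eqref{eq:taylor},
\begin{equation}\label{eq:window}
\Big|g^m(s)-\sum_{j\le K}g_j^ms^j\Big|\le C(ms)^{K+1}.
\end{equation}
Apply \eqref{eq:local} with $n$ replaced by $m+1$, and define $s_0$ by $s_0^{K+1}=e^{-m/(3K)}$. We find that
\[
\Big|\sum_{j\le K}(g_j^{m+1}-g_j^m)s^j\Big|\le Cm^{K+1}s_0^{K+1}\qquad\text{for }0\le s\le s_0 .
\]
All norms on polynomials of degree at most $K$ are equivalent. Hence $|g_j^{m+1}-g_j^m|\le Cm^{K+1}s_0\le Ce^{-cm}$. Since $|g_j^1|\le C$ and $g_j^m=g_j$ for $m\ge n$, the first two claims follow.

Combining them with \eqref{eq:local} and \eqref{eq:window}, we obtain
\[
\Big|g(s)-\sum_{j\le K}g_js^j\Big|\le C\big((ms)^{K+1}+e^{-cm}\big).
\]
Choose $m$ to be a large multiple of $\log(2/s)$. This proves the last claim up to a power of $\log(2/s)$. To remove the logarithm, apply this result with $K+1$ in place of $K$ and use $|g_{K+1}|\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
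Assume $\nu\ne0$, and put $s=\gamma^2$ and $\hat\nu=\nu/s$. Then $\gamma(\hat\nu)=1\le|\hat\nu|$. Starting from the highest frequency, group consecutive shells, closing a group as soon as its mass reaches $1$. Each group has mass at most $2$, and the number of groups is $n\le|\hat\nu|+1\le2|\nu|/s$.

Apply Proposition \ref{prop:incr} to $\hat\nu_{[i,n]}$ for each $i$, and sum over $i$. This gives $|\Lambda_j(\hat\nu)|\le Cn$ for $j\le K$, which proves the second bound by homogeneity. If $s\le1$, it also gives
\[
\Big|\Lambda(\nu)-\sum_{j\le K}\Lambda_j(\nu)\Big|\le Cns^{K+1}\le C\gamma^{2K}|\nu|.
\]
If $s>1$, the first bound follows from the second and from $0\le\Lambda(\nu)\le|\nu|$.
\end{proof}

\subsection{Identifying the exponent}

\begin{proof}[Proof of Theorem \ref{thm:log}]
By Lemma \ref{lem:lip} we may assume that $n$ is an integer and $\nu=\gamma^2\ell_n$. Take single shells as the groups. By dilation invariance, $g_j^m=\Lambda_j(\ell_m)-\Lambda_j(\ell_{m-1})$. By Proposition \ref{prop:incr}, these increments converge exponentially fast to a limit $c_j$. Thus $\Lambda_j(\ell_n)=nc_j+O(1)$, and the expansion follows from Theorem \ref{thm:main}. Proposition \ref{prop:three} gives $c_1$ and $c_2$.

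The vectors $a+b$ and $b+c$, together with any one of $a$, $b$, $c$, $a+b+c$, have Gram determinant $\Delta^2$. Let $r_{\min}$ and $r_{\max}$ be the least and the greatest of $|a|,|b|,|c|$. By Hadamard's inequality,
\[
|\K|\le\frac{\Delta^2}{xyP}\le\min(1,r_{\min}^2/P).
\]
Averaging over the direction of the longest vector bounds the angular mean of $|\K|$ by $Cr_{\min}/r_{\max}$. So the integral \eqref{eq:c3} converges absolutely. Since $\K$ is homogeneous of degree zero, dominated convergence shows that \eqref{eq:c3} equals $\lim_n\Lambda_3(\ell_n)/n$.

By homogeneity and the scale invariance of $dr/r$, the integral \eqref{eq:c3} is unchanged if the $\omega_i$ are replaced by independent standard Gaussian vectors. For $d\ge3$ the integrand is then positive by Lemma \ref{lem:pos}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:z}]
Let $\nu_N$ be the spectral measure of $V_0+\dots+V_N$, and put $n=(N+1)\log3$. The image of $\nu_N/\gamma^2$ under $k\mapsto-\log|k|$ is the convolution of Lebesgue measure on $[0,n]$ with a fixed probability measure. That measure has a finite first moment, because $\mathcal C$ is smooth and compactly supported. Hence $\|\nu_N-\gamma^2\ell_n\|_{TV}\le C_0\gamma^2$, with $C_0$ independent of $N$.

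The numbers $\lambda_N=9\M_N/\M_{N+1}$ lie in $[9,9\cdot3^{\gamma^2}]$ by Lemma \ref{lem:lip}, and $3Z_t^{N+1}=Z^N_{\lambda_Nt}$. So every limit point $\lambda$ of this sequence is such that $Z_{\lambda\cdot}$ and $3Z$ have the same law.

At most one $\lambda>0$ has this property. Otherwise $Z_{\vartheta\cdot}$ and $Z$ would have the same law for some $\vartheta<1$, and iteration and continuity would force $Z\equiv0$. Thus $\lambda_N$ converges to a number $3^{z_d}$, and
\[
z_d=2-\lim_{N\to\infty}\frac{\log\M_N}{N\log3}=2+\lim_{n\to\infty}\frac{\Lambda(\gamma^2\ell_n)}n .
\]
The last expression does not involve $\mathcal C$, and Theorem \ref{thm:log} gives its expansion.
\end{proof}

\section{Proof of the Bounds at Arbitrary Disorder}\label{sec:strong}

In this section we prove Theorem \ref{thm:strong}, and all constants are absolute. By Lemmas \ref{lem:lip} and \ref{lem:per}, it suffices to prove the bounds for $\nu^L$ with $L$ large.

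We build $\nu^L$ continuously, adding one orbit of the signed permutations at a time, in order of increasing $|k|$. Let $\rho$ be the measure already present at some stage. Dilate so that the current orbit lies on the unit sphere, and let $\Av$ denote the average over $k$ in this orbit. Normalize $G$ so that $\|F\|=1$. By \eqref{eq:first}, it suffices to prove that
\begin{equation}\label{eq:goal}
\frac1{d+C\gamma^2\sqrt d}\le\Av\|\Pi\psi_kF\|^2\le\frac{(1+C\delta)^2}d,\qquad\text{where }\delta=\frac{\gamma+\gamma^4}{\sqrt d}.
\end{equation}

The measure $\rho$ is supported in the unit ball. Sum over shells and use the isotropy of $\nu$. Since the rounding errors vanish as $L\to\infty$, for large $L$ we have
\begin{equation}\label{eq:mom}
\int|k\cdot q|^p\rho(dq)\le C\gamma^2d^{-p/2}\qquad(|k|=1,\ p=1,2,4).
\end{equation}
In particular $\int|q|^2\rho(dq)\le C\gamma^2$. Write $D_k=k\cdot\nabla$. Cubic symmetry and \eqref{eq:grad} give
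\begin{equation}\label{eq:av}
\Av\|k\cdot F\|^2=\frac1d,\qquad\Av\|\kappa^{1/2}D_kG\|^2\le\frac{C\gamma^2}{d^{3/2}}.
\end{equation}

\subsection{The lower bound}

Take $u=\psi_k\,k\cdot G$. Since $G$ is curl free, $\nabla u=\psi_k\big(ik(k\cdot G)+D_kG\big)$. Since $J$ is divergence free,
\[
|\E(\psi_kF,\kappa^{1/2}\nabla u)|=\|k\cdot F\|^2,\qquad\|\kappa^{1/2}\nabla u\|^2=\|k\cdot F\|^2+\|\kappa^{1/2}D_kG\|^2 .
\]
In the inner product we may replace $\psi_kF$ by $\Pi\psi_kF$. Average over $k$, and apply the Cauchy--Schwarz inequality and \eqref{eq:av}. This gives the lower bound in \eqref{eq:goal}.

\subsection{The upper bound}

The projection $\Pi(\kappa^{-1/2}Y)$ depends only on $\nabla\cdot Y$. If $Y$ is divergence free, then $\psi_kY$ and $\psi_k\big(k(k\cdot Y)+iD_kY\big)$ have the same divergence. Using this with $Y=J$, and then with $Y=D_kJ$, we obtain
\begin{equation}\label{eq:upper}
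\|\Pi\psi_kF\|\le\big(\|k\cdot F\|^2+\|\kappa^{-1/2}k\cdot D_kJ\|^2\big)^{1/2}+\|\kappa^{-1/2}D_k^2J\| .
\end{equation}

Put $\phi=D_kh$, $\phi'=D_k^2h$ and $\epsilon=(\gamma+\gamma^2)/\sqrt d$. Then $\epsilon^2\le C\delta/\sqrt d$. By \eqref{eq:rules}, \eqref{eq:ibp} and \eqref{eq:mom},
\[
\|\phi F\|+\|\phi\cS\psi_qF\|\le C\epsilon,\qquad\|\phi'F\|\le C\delta/\sqrt d .
\]
For $Y=\phi F$ or $Y=\cS\phi F$, it follows that $\|Y\|\le C\epsilon$ and $\|\partial_{\psi_q}Y\|\le C(\epsilon+|k\cdot q|)$. A second application of \eqref{eq:ibp} yields
\[
\|\phi^2F\|+\|\phi\cS\phi F\|\le C\epsilon^2 .
\]

Translating $h$ translates $J$. Hence $D_k^2J=\partial_\phi^2J+\partial_{\phi'}J$, where the directions $\phi$ and $\phi'$ are held fixed. The rules \eqref{eq:rules} now give
\[
\kappa^{-1/2}D_k^2J=\tfrac12(1+\cS)(\phi\cS\phi F+\phi'F).
\]
So the last term in \eqref{eq:upper} is at most $C\delta/\sqrt d$.

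Finally,
\[
\kappa^{-1/2}k\cdot D_kJ=\phi\,k\cdot F+\kappa^{1/2}k\cdot D_kG,\qquad\|\phi\,k\cdot F\|^2\le\|\phi^2F\|\,\|k\cdot F\| .
\]
Together with \eqref{eq:av}, this shows that $\Av\|\kappa^{-1/2}k\cdot D_kJ\|^2\le C\delta/d$. Taking the root mean square of \eqref{eq:upper} over the orbit gives the upper bound in \eqref{eq:goal}, and Theorem \ref{thm:strong} is proved.\qed

\end{document}
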